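\documentclass[11pt]{amsart}
\usepackage[hmargin=2.5cm,vmargin=3.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathrm B}
\newcommand{\A}{\mathbf A}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ab}{\mathrm{Ab}}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cre}{cr}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{thmx}{Theorem}
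\renewcommand{\thethmx}{\Alph{thmx}}

\begin{document}
\title{Stable Homology for Homotopy Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the integral homology of classifying spaces of homotopy automorphisms after stabilization by wedge sums. For iterated wedge sums of the suspension of a connected finite complex, it is the homology of the algebraic $K$-theory of a ring spectrum. For spheres of any fixed dimension $d\ge2$, it is the homology of Waldhausen's $A$-theory of a point. For an arbitrary connected finite complex of dimension at most $d$, stabilized by $d$-spheres, it is given by the $A$-theory of the $(d-1)$-type of the complex. This is the analogue for finite complexes of the theorem of Galatius and Randal-Williams on stable moduli spaces of manifolds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

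Wedging with a fixed pointed space defines stabilization maps between classifying spaces of homotopy automorphisms. This raises two questions: do the invariants of these spaces stabilize, and what is their limit? For wedge sums of circles, the homology stabilizes by Hatcher and Vogtmann \cite{HV98}, and Galatius \cite{Gal11} proved that the limit is the homology of $Q_0S^0$. For the $n$-fold wedge sum $X_n$ of a simply connected finite complex $X$, Lindell and Saleh \cite{LS} proved that the rational homotopy groups of $\aut_*(X_n)$ are representation stable. When $X$ is a sphere, Miller, Patzt and Petersen \cite{MPP} proved homological stability with $\Z[\frac12]$-coefficients.

Less is known about the limit. Berglund and Madsen \cite{BM20} and Stoll \cite{Sto24} computed it rationally in the parallel setting of connected sums of products of spheres. Waldhausen \cite{Wal85} identified it integrally for wedge sums of spheres, but only after letting the dimension of the spheres tend to infinity as well.

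In this paper we compute the integral stable homology in fixed dimension. The input is the finiteness property that underlies representation stability: the relevant homotopy groups have \emph{finite degree} as functors of the set of wedge summands. We show that this property forces the stable homology to be that of algebraic $K$-theory.

For a pointed space $X$, the functor $L\mapsto\map_*(X,X\wedge L)$ on finite pointed sets is a $\Gamma$-space. Composition makes the associated connective spectrum into a ring spectrum $E_X$; see Section \ref{sec:ring}. We write $\A(B)$ for Waldhausen's $K$-theory space of finite retractive spaces over $B$, and $\A_0(B)$ for its identity component. Our first main result is:

\begin{restatable}{thmx}{theoremone}\label{thmA}
Let $X$ be the reduced suspension of a connected finite CW-complex. There is a map
$$\hocolim_n\B\aut_*(X_n)\longrightarrow\B\GL(E_X)$$
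that induces an isomorphism on integral homology. If $X=S^d$ with $d\ge2$, then $E_X$ is the sphere spectrum, and the stable homology is that of $\A_0(*)$.
\end{restatable}

For $S^d$, the Freudenthal suspension theorem gives this only in degrees below $d$. The statement is false for $d=1$, by Galatius' theorem. Since $\A(*)\simeq QS^0\times\mathrm{Wh}^{\mathrm{Diff}}(*)$ \cite{WJR13}, the whole smooth Whitehead space appears in the passage from circles to $2$-spheres, and nothing changes after that.

Our second main result concerns arbitrary finite complexes, with any fundamental group. Write $S^d_g$ for the wedge sum of $g$ copies of $S^d$, and $\aut_Y(X)$ for the homotopy automorphisms of $X$ relative to $Y$. Let $X\to B$ be the Postnikov section that kills the homotopy groups in degrees $\ge d$. It is unchanged by wedging with $S^d$. A family of spaces equivalent to $X\vee S^d_g$ under $Y$ therefore determines a family of spaces equivalent to $B$. It also has a parametrized Euler characteristic in their $A$-theory, as in \cite{DWW03}, which we translate into the identity component.

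\begin{restatable}{thmx}{theoremtwo}\label{thmB}
Let $d\ge2$, let $Y$ be a connected pointed space, and let $X$ be a connected space obtained from $Y$ by attaching finitely many cells of dimension $\le d$. Let $B$ be the $(d-1)$-st Postnikov section of $X$. Then the parametrized Euler characteristic
$$\hocolim_g\B\aut_Y(X\vee S^d_g)\longrightarrow\A_0(B)\hq\aut_Y(B)$$
induces an isomorphism on integral homology.
\end{restatable}

For example, if $X$ is a finite $2$-complex with fundamental group $\pi$, then $\B\aut_*(X\vee S^2_g)$ has the stable homology of $\A_0(\B\pi)\hq\Aut(\pi)$. If $Y=X$, there is no condition on the connected space $X$, and the stable homology is that of $\A_0(B)$. We deduce Theorem \ref{thmB} from Theorem \ref{thm:moduli}, which treats complexes over an arbitrary connected space $B$.

\begin{rmk}
Theorem \ref{thmB} is modelled on the theorem of Galatius and Randal-Williams \cite{GRW17} for $2n$-manifolds stabilized by $S^n\times S^n$, recently extended to odd-dimensional triads by Lobo Fernandes \cite{LF25}. The Postnikov section replaces their tangential $n$-type, and $A$-theory replaces their Thom spectrum. Their result is a family version of Kreck's stable classification of manifolds. Ours is a family version of Whitehead's theorem \cite{Whi39} that finite $d$-complexes with the same $(d-1)$-type become equivalent after wedging with $d$-spheres. We follow \cite{GRW17} in proving invariance under one kind of cell attachment at a time.

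Several other ideas come from earlier work. The ring spectrum $E_X$ is Schwede's stable homotopy ring of an algebraic theory \cite{Sch01}. The tower in Section \ref{sec:wedge} is Goodwillie's construction $T_p$ \cite{Goo03}, in the form used by Hopkins \cite{Hop84} to study desuspension. We use Scorichenko's theorem and Pirashvili's vanishing lemma from functor homology, and the alternating sums in Section \ref{sec:complexes} adapt Scorichenko's cancellation argument \cite{FP03,Dja12}. Rationally, the case of spheres in Theorem \ref{thmA} already follows from Borel's vanishing theorem by the method of \cite{BM20}.
\end{rmk}

\begin{rmk}
Our theorems concern the colimit, and we prove no stable range. We do not determine the stable homology of $\B\aut_*(X_n)$ for general $X$ that are not suspensions, nor that of the boundary relative automorphisms of connected sums.
\end{rmk}

Theorem \ref{thmA} is a case of a theorem about cogroup objects, which also applies to the free nilpotent groups $N_{c,n}$ of class $c$ and rank $n$. Szymik proved homological stability for their automorphism groups and computed the rational stable homology \cite{Szy14,Szy19}. As a by-product we obtain the integral answer. For large $c$, it approaches the homology of $\A_0(*)$ rather than the stable homology of automorphism groups of free groups.

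\begin{restatable}{thmx}{theoremthree}\label{thmC}
Let $E_c$ be the ring spectrum of the $\Gamma$-space that sends a pointed set to the free nilpotent group of class $c$ on it. Then $\colim_nH_*(\Aut(N_{c,n}))\cong H_*(\B\GL(E_c))$. In degrees $\le\log_2(c+1)$, this is the homology of $\A_0(*)$.
\end{restatable}

\subsection{Structure of the paper}
Section \ref{sec:degree} reviews functors of finite degree and proves a vanishing theorem for the stable homology of general linear groups. Section \ref{sec:wedge} treats iterated wedge sums and proves Theorems \ref{thmA} and \ref{thmC}. Section \ref{sec:complexes} treats finite complexes and proves Theorem \ref{thmB}.

\section{Functors of finite degree and general linear groups}\label{sec:degree}

\subsection{Conventions}
We work in $\infty$-categories, so all limits, colimits and fibres are homotopy invariant. A \emph{group} in spaces is a grouplike $E_1$-space. A map is $k$-connected if its fibres are $(k-1)$-connected. A cube is $k$-cartesian if the map from its initial vertex to the limit of the other vertices is $k$-connected, and $k$-cocartesian is defined dually. Homology has integer coefficients unless others are indicated.

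We use two facts about colimits. Geometric realization preserves fibre sequences with levelwise connected base \cite[Theorem B.4]{BF78}. The functor $\Omega^k$ preserves sifted colimits of pointed $(k-1)$-connected spaces \cite[Corollary 5.2.6.18]{Lur17}.

\subsection{Cross effects}
Let $\C$ be a pointed $\infty$-category with finite coproducts. For objects $Z_1,\dots,Z_s$, let $\rho_i$ be the endomorphism of $Z_1\vee\dots\vee Z_s$ that collapses $Z_i$.

\begin{dfn}
Let $A$ be a functor from $\C$ to discrete groups. Its \emph{cross effect} $\cre_sA(Z_1,\dots,Z_s)$ is the intersection of the kernels of the maps $A(\rho_i)$. The functor has \emph{degree} $\le r$ if $\cre_{r+1}A$ is trivial. For a functor $F$ from $\C$ to pointed spaces, $\cre_sF(Z_1,\dots,Z_s)$ is the total fibre of the cube $I\mapsto F(\bigvee_{i\notin I}Z_i)$. A functor is \emph{reduced} if it is trivial on the zero object.
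\end{dfn}

The edges of this cube have compatible sections. Hence $\pi_j\cre_sF=\cre_s\pi_jF$ for $j\ge1$, and also for $j=0$ if the values of $F$ are connected or are groups. For the same reason $\cre_s$ is exact, so functors of degree $\le r$ are closed under subfunctors, quotients and extensions.

If $A$ takes values in abelian groups, then $\cre_sA$ is the image of the idempotent $\prod_i(1-A(\rho_i))$. The group $A(Z_1\vee\dots\vee Z_s)$ is then the direct sum of the cross effects of all subfamilies of the $Z_i$. It follows that composites of functors of finite degree between additive categories have finite degree. If $\C$ is additive and $A$ has degree $\le r$, where $r\ge1$, then $\cre_rA$ is additive in each variable. Moreover, the map
\begin{equation}\label{eq:fold}
\cre_rA(Z,\dots,Z)\longrightarrow A(Z)
\end{equation}
induced by the fold map has cokernel of degree $<r$. Indeed, its image for $Z=Z_1\oplus\dots\oplus Z_r$ contains $\cre_rA(Z_1,\dots,Z_r)$.

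We need the following cases of the higher Blakers--Massey theorems.

\begin{thm}[{\cite[Theorems 2.3 and 2.6]{Goo92}}]\label{thm:BM}
Consider an $s$-cube of spaces, with $s\ge1$.
\begin{itemize}
\item[(a)] If it is strongly cocartesian and its initial edges are $k$-connected, then it is $(1+s(k-1))$-cartesian.
\item[(b)] If every face of dimension $t\ge1$ is $t$-cartesian, then it is $(2s-1)$-cocartesian.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:wedge}
Let $Y$ be a pointed space, and let $Z_1,\dots,Z_s$ be $(k-1)$-connected pointed spaces, with $k\ge2$. The total fibre of the cube $I\mapsto Y\vee\bigvee_{i\notin I}Z_i$ is $s(k-1)$-connected.
\end{cor}

\begin{proof}
The cube is strongly cocartesian, and collapsing $Z_i$ is a $k$-connected map.
\end{proof}

\begin{lemma}\label{lem:homdeg}
Let $F$ be a functor from $\C$ to pointed connected spaces such that $\pi_jF$ has degree $\le j$ for all $j\ge1$. Then $H_qF$ has degree $\le q$ for all $q$.
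\end{lemma}

\begin{proof}
Consider the cube defining $\cre_sF$. Taking fibres in one direction gives another cube of connected spaces with compatible sections. By induction, a face is therefore $t$-cartesian as soon as its total fibre is $(t-1)$-connected. The total fibre of a $t$-dimensional face is connected. Its $j$-th homotopy group is contained in a value of $\cre_t\pi_jF$, which is trivial for $j<t$.

By Theorem \ref{thm:BM}(b), the total cofibre has no reduced homology below degree $2s$. Since the cube is split, this homology in degree $q+s$ is $\cre_sH_qF$. So $\cre_sH_qF=0$ for $q<s$.
\end{proof}

In particular, $A\mapsto H_q(K(A,j))$ has finite degree on abelian groups for $j\ge1$. By the universal coefficient theorem, so does the functor $(A,D)\mapsto H_q(K(A,j);D)$ on pairs of abelian groups.

\subsection{A vanishing theorem}
Let $R$ be a ring, and let $\cP$ be the category of finitely generated free $R$-modules. A \emph{bifunctor} is a functor $D\colon\cP^{\mathrm{op}}\times\cP\to\Ab$. It determines a $\GL(R)$-module
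$$D_\infty=\colim_nD(R^n,R^n),$$
where the colimit uses the standard projections and inclusions, and $\gamma$ acts by $D(\gamma^{-1},\gamma)$. We write $\HH_*(\cP;D)$ for the Hochschild--Mitchell homology of $\cP$, that is, the left derived functors of the coend of $D$.

\begin{thm}[Scorichenko, see \cite{FP03} and \cite{Dja12}]\label{thm:Sco}
Let $\Phi$ be the fibre of $\B\GL(R)\to\B\GL(R)^+$. If $D$ has finite degree in both variables, then $H_*(\Phi;D_\infty)\cong\HH_*(\cP;D)$.
\end{thm}

The theorem is usually stated for projective modules. This makes no difference, since $D$ extends uniquely to the idempotent completion, with the same degree and homology. By the Serre spectral sequence, $\HH_*(\cP;D)=0$ then implies $H_*(\GL(R);D_\infty)=0$.

\begin{lemma}[Pirashvili]\label{lem:Pir}
Let $\Xi(Q;P_1,\dots,P_s)$ be a functor that is contravariant of degree $<s$ in $Q$, and covariant and reduced in each $P_i$. Then $D(Q,P)=\Xi(Q;P,\dots,P)$ satisfies $\HH_*(\cP;D)=0$.
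\end{lemma}

\begin{proof}
The direct sum functor $\cP^s\to\cP$ is adjoint to the diagonal. This gives
$$\HH_*(\cP;D)\cong\HH_*\big(\cP^s;\ \Xi(Q_1\oplus\dots\oplus Q_s;P_1,\dots,P_s)\big).$$
Indeed, both restrictions of $\Xi$ are exact, take representable functors to representable functors, and have the same coend. The coefficients on the right split into cross effects in the $Q_i$, each of which is independent of some $Q_i$. For such a summand, the homology of the $i$-th factor $\cP$ is the derived colimit of a functor that vanishes on the terminal object. It is therefore zero.
\end{proof}

\begin{dfn}\label{dfn:negl}
A bifunctor $A(Q,P)$ is \emph{admissible} if it is additive in $Q$, and reduced of finite degree in $P$. It is \emph{diagonal} if $A(Q,P)=A'(Q;P,P)$, where $A'$ is additive in $Q$ and reduced of finite degree in each of the other two variables. A bifunctor is \emph{negligible} if it has the form $\Psi(A_0,A_1,\dots,A_m)$, where
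\begin{itemize}
\item $A_0$ is diagonal and $A_1,\dots,A_m$ are admissible, and
\item $\Psi\colon\Ab^{m+1}\to\Ab$ has finite degree and vanishes when its first argument does.
\end{itemize}
\end{dfn}

\begin{prop}\label{prop:negl}
If $D$ is negligible, then $H_*(\GL(R);D_\infty)=0$.
\end{prop}

\begin{proof}
The bifunctor $D$ has finite degree in both variables, so it suffices to show that $\HH_*(\cP;D)=0$. Fix $A_0,\dots,A_m$, and write $D_\Psi$ for the bifunctor defined by $\Psi$. The assignment $\Psi\mapsto D_\Psi$ is exact. We use induction on the degree $r$ of $\Psi$, regarded as a functor on the additive category $\Ab^{m+1}$. If $r=0$, then $\Psi=0$.

Let $r\ge1$, and put $\Psi^\#(Z)=\cre_r\Psi(Z,\dots,Z)$. By multi-additivity, $D_{\Psi^\#}$ is a direct sum of bifunctors $\cre_r\Psi(A_{i_1},\dots,A_{i_r})$, where $A_i$ is placed in the $i$-th factor of $\Ab^{m+1}$. The summands in which no index is $0$ vanish. In any other summand, give one occurrence of $A_0$ two covariant variables, and give each remaining argument one. The result has degree $\le r$ in $Q$ and is reduced in each of $r+1$ covariant variables. By Lemma \ref{lem:Pir}, $\HH_*(\cP;D_{\Psi^\#})=0$.

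The kernel $\Psi'$ and cokernel $\Psi''$ of the map $\Psi^\#\to\Psi$ in \eqref{eq:fold} vanish when the first argument does. Since $\Psi''$ has degree $<r$, we get $\HH_q(\cP;D_\Psi)\cong\HH_{q-1}(\cP;D_{\Psi'})$. As $\Psi'$ again has degree $\le r$, induction on $q$ finishes the proof.
\end{proof}

We will apply this to towers of fibrations. Call a connected space $Y$, with a homomorphism $\pi_1Y\to\GL(R)$, \emph{$q$-good} if $H_i(Y;D_\infty)=0$ for all $i\le q$ and all negligible $D$. Thus $\B\GL(R)$ is $q$-good for every $q$.

\begin{prop}\label{prop:good}
Let $Y$ be $q$-good, and let $Y'\to Y$ have connected fibre $\Phi$. Suppose that for each $j\ge1$ there are an admissible bifunctor $A_j$ and a $\pi_1Y'$-equivariant isomorphism $\pi_j\Phi\cong(A_j)_\infty$. Then $Y'$ is $q$-good. If all the $A_j$ are diagonal, then $H_i(Y')\to H_i(Y)$ is an isomorphism for $i\le q$.
\end{prop}

\begin{proof}
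Using the Moore--Postnikov tower, we may assume that $\Phi=K(A_\infty,j)$ for a single admissible $A$. Homology commutes with sequential colimits, so the Serre spectral sequence with coefficients in $D_\infty$ has
$$E^2_{i,l}=H_i\big(Y;\ H_l(K(A,j);D)_\infty\big).$$
If $D$ is negligible, so is the bifunctor $H_l(K(A,j);D)$, which proves the first claim. If $A$ is diagonal, then $H_l(K(A,j);\Z)$ is negligible for $l\ge1$, which proves the second.
\end{proof}

\section{Homotopy automorphisms of iterated wedge sums}\label{sec:wedge}

\subsection{The ring spectrum of a cogroup}\label{sec:ring}
A \emph{$\Gamma$-group} is a reduced functor $F$ from finite pointed sets to groups in spaces. We extend it to pointed simplicial sets by $F(L)=|F(L_\bullet)|$. The extension is homotopy invariant and preserves geometric realizations.

Let $X$ be a cogroup object in a pointed $\infty$-category with finite coproducts, for example a suspension. Write $X_n$ for its $n$-fold coproduct. Then $F_X(L)=\map(X,X\wedge L)$ is a $\Gamma$-group. We call $X$ \emph{polynomial} if $\pi_jF_X$ has finite degree for every $j\ge0$.

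Let $\C$ be the $\infty$-category obtained by freely adjoining sifted colimits to the full subcategory on the $X_n$ \cite[\S5.5.8]{Lur09}. It is pointed and has all limits and colimits. The inclusion of the $X_n$ is fully faithful and preserves finite coproducts. The functor $U=\map(X,-)$ on $\C$ takes values in groups and preserves limits and sifted colimits. In particular, $U(X\wedge L)=F_X(L)$ for every pointed simplicial set $L$. Throughout this section, suspensions of the $X_n$ are formed in $\C$.

Let $E_X$ be the endomorphism ring spectrum of $X$ in the Spanier--Whitehead category of $\C$. Its underlying spectrum is that of the $\Gamma$-space $F_X$, so it is connective, and
$$\GL_n(E_X)=\colim_k\aut(\Sigma^kX_n).$$
The goal of this section is the following theorem.

\begin{thm}\label{thm:cogroup}
If $X$ is a polynomial cogroup object, then $\hocolim_n\B\aut(X_n)\to\B\GL(E_X)$ induces an isomorphism on integral homology.
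\end{thm}

\subsection{A tower approximating desuspension}
For an object $Z$ and a finite set $I$, let $Z*I$ be the union of $|I|$ cones on $Z$ along their bases. Thus $Z*\varnothing=Z$, and for nonempty $I$ the object $Z*I$ is a wedge of $|I|-1$ copies of $\Sigma Z$. Put $[p]=\{0,\dots,p\}$. For a reduced functor $F$, define
$$T_pF(Z)=\lim_{\varnothing\ne I\subseteq[p]}F(Z*I),\qquad
\Lambda_pF(W_0,\dots,W_{p-1})=\lim_{\varnothing\ne I\subseteq[p-1]}F\Big(\bigvee_{i\in I}W_i\Big).$$
Separating the subsets of $[p]$ that contain $p$ from those that do not gives a fibre sequence
\begin{equation}\label{eq:tower}
T_pF(Z)\longrightarrow T_{p-1}F(Z)\longrightarrow\Lambda_pF(\Sigma Z,\dots,\Sigma Z).
\end{equation}
If $F$ takes values in groups, then
\begin{equation}\label{eq:Lambda}
\Lambda_pF\simeq\Omega^{p-1}\cre_pF.
\end{equation}
Indeed, $\Lambda_pF=\Omega\Lambda_p\B F$ is the total fibre of the cube of inclusions $I\mapsto\B F(\bigvee_{i\in I}W_i)$. The fibre of a section is the loop space of the fibre of its retraction. Applying this in each direction identifies the total fibre with $\Omega^p\cre_p\B F$.

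\begin{lemma}\label{lem:conn}
Let $F$ be a $\Gamma$-group whose values on sets are $(m-1)$-connected, where $m\ge0$. If $L_1,\dots,L_s$ are finite wedges of $k$-spheres, then $\cre_sF(L_1,\dots,L_s)$ is $(m-1+sk)$-connected.
\end{lemma}

\begin{proof}
For $k=0$, this follows from $\pi_j\cre_sF=\cre_s\pi_jF$. The functor $\cre_s\B F$ is obtained by repeatedly taking fibres of maps of connected spaces. So $\cre_sF$ preserves geometric realizations in each variable. Now $\Sigma L$ is the realization of a simplicial object whose terms are wedges of copies of $L$ and whose term in degree $0$ is trivial. A simplicial space with $c$-connected terms and contractible term in degree $0$ has $(c+1)$-connected realization. Hence each suspension of one variable raises the connectivity by one.
\end{proof}

\begin{lemma}\label{lem:conv}
Let $F$ be a $\Gamma$-group such that $\pi_jF$ has degree $\le p$ for all $j\le m$. Then $F(S^0)\to T_pF(S^0)$ is $m$-connected.
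\end{lemma}

\begin{proof}
Let $\Theta_pF$ be the total fibre of the cube $I\mapsto\B F(S^0*I)$, for $I\subseteq[p]$. There are fibre sequences
$$F(S^0)\to T_pF(S^0)\to\Theta_pF,\qquad\Theta_pF\to\Theta_{p-1}F\to\Lambda_pF(S^1,\dots,S^1).$$
It suffices to show that $\Theta_pF$ is $m$-connected. An extension of $\Gamma$-groups remains an extension after geometric realization, so $\Theta_p$ takes it to a fibre sequence. We treat two cases and then combine them.

Suppose first that the values of $F$ are $m$-connected. Then $\Theta_0F=\B F(S^0)$ is $(m+1)$-connected. So is $\Lambda_iF(S^1,\dots,S^1)$ for each $i\ge1$, by \eqref{eq:Lambda} and Lemma \ref{lem:conn}. By induction, $\Theta_iF$ is $m$-connected for all $i$.

Suppose next that $F=K(A,j)$, where $A$ is a functor to abelian groups of degree $\le p$. The cube defining $\Theta_pF$ is then obtained by applying $\Omega^\infty$ to a shift of the cube of chain complexes $I\mapsto A((S^0*I)_\bullet)$. In each simplicial degree, this is a split cube of inclusions $I\mapsto A(S^0\vee\bigvee_{i\in I}L_i)$. Its total cofibre is a summand of $\cre_{p+1}A(S^0\vee L_0,L_1,\dots,L_p)=0$. So the cube is cartesian, and $\Theta_pF$ is contractible.

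In general, the groups $\pi_0F(L)$ are nilpotent of class $\le p$. Indeed, a commutator of $p+1$ elements is the image under the fold map of a commutator in $\cre_{p+1}\pi_0F(L,\dots,L)$. The Postnikov tower and the lower central series thus express the $m$-truncation of $F$ as a finite iterated extension of functors of the second kind. The $m$-connected cover of $F$ is of the first kind.
\end{proof}

From now on $X$ is polynomial. Call an object of $\C$ \emph{$k$-spherical} if it is equivalent to $\Sigma^kX_n$ for some $n$. Note that $\map(\Sigma^kX_n,-)=(\Omega^kU)^n$. We write $T_pW$ and $\Lambda_p(W_0,\dots,W_{p-1})$ for the constructions above applied to the identity functor of $\C$, and we abbreviate $\Lambda_p(\Sigma W,\dots,\Sigma W)$ to $\Lambda_pW$.

\begin{prop}\label{prop:tower}
Let $k\ge0$, and let $Z$ and $W$ be $k$-spherical.
\begin{itemize}
\item[(a)] The space $\map(Z,\Lambda_pW)$ is $(p-1)k$-connected for $p\ge1$.
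\item[(b)] The connectivity of $\map(Z,W)\to\map(Z,T_pW)$ tends to infinity with $p$, uniformly in $Z$ and $W$.
\item[(c)] If $k\ge1$, the suspension map $\map(Z,W)\to\map(\Sigma Z,\Sigma W)$ is $k$-connected.
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{eq:Lambda} and Lemma \ref{lem:conn}, $U\Lambda_pW$ is $pk$-connected. This gives (a).

For (b), apply Lemma \ref{lem:conv} to the $\Gamma$-group $L\mapsto U(W\wedge L)$. The degree of each of its homotopy groups is bounded independently of $W$. This holds by assumption if $k=0$, and by Lemma \ref{lem:conn} if $k\ge1$.

For (c), note that $T_1W=\Omega\Sigma W$. By (a) and \eqref{eq:tower}, the map $\map(Z,T_pW)\to\map(Z,T_{p-1}W)$ is $k$-connected for $p\ge2$. Now use (b).
\end{proof}

Put $R=\pi_0E_X$. By (c), for each $k\ge1$ the homotopy category of $k$-spherical objects is equivalent to the category $\cP$ of finitely generated free $R$-modules, compatibly with suspension.

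\subsection{Automorphisms along the tower}
Let $N_pZ$ be the diagram $I\mapsto Z*I$ on the nonempty subsets of $[p]$. For any diagram $N$ of this shape that vanishes on singletons, there is a natural equivalence
\begin{equation}\label{eq:adj}
\map(N_pZ,N)\simeq\map(Z,\lim N).
\end{equation}
To see this, complete $N$ to a cartesian cube. The full cube $I\mapsto Z*I$ is left Kan extended from the subsets with at most one element. So a map of cubes is determined by its components on those subsets, and only the component at $\varnothing$ carries information.

In particular, $\map(N_pZ,N_pW)\simeq\map(Z,T_pW)$. We obtain a tower of groups
$$\aut(Z)\to\dots\to\aut(N_pZ)\to\aut(N_{p-1}Z)\to\dots\to\aut(N_1Z)=\aut(\Sigma Z).$$
It is compatible with stabilization, because $N_p$ preserves coproducts. Fix $k\ge0$, and put $Y_p=\hocolim_n\B\aut(N_p\Sigma^kX_n)$. Then $\pi_1Y_p$ maps to $\pi_1Y_1=\GL(R)$.

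\begin{prop}\label{prop:layers}
The connectivity of $\hocolim_n\B\aut(\Sigma^kX_n)\to Y_p$ tends to infinity with $p$. For $p\ge2$, the fibre of $Y_p\to Y_{p-1}$ is connected. Its homotopy groups are $\pi_1Y_p$-equivariantly of the form $A_\infty$, for diagonal bifunctors $A$.
\end{prop}

\begin{proof}
Let $Z=\Sigma^kX_n$. By Proposition \ref{prop:tower}(a),(b), all maps in the tower
$$\map(Z,Z)\to\dots\to\map(N_pZ,N_pZ)\to\dots\to\map(\Sigma Z,\Sigma Z)$$
are surjective on $\pi_0$. Suppose that $f\colon Z\to Z$ has invertible suspension. Then every $N_pf$ is invertible, and hence so is $f$, by Proposition \ref{prop:tower}(b). So at every level of the tower, the invertible components are exactly those over $\aut(\Sigma Z)$. This proves the first claim and the connectedness of the fibre. It also shows that $\pi_0\aut(Z)\to\pi_0\aut(N_pZ)$ is surjective.

Let $K$ be the fibre of $\aut(N_pZ)\to\aut(N_{p-1}Z)$. Given a map $f\colon Z\to W$, consider the fibre of $\map(N_pZ,N_pW)\to\map(N_{p-1}Z,N_{p-1}W)$ that contains $N_pf$. By \eqref{eq:tower} and \eqref{eq:adj}, it is identified with
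$$\Omega\map(Z,\Lambda_pW)=\map(\Sigma Z,\Lambda_pW).$$
This identification is natural for pre- and postcomposition. Define
$$A'_j(V;W_0,\dots,W_{p-1})=\pi_j\map\big(V,\Lambda_p(W_0,\dots,W_{p-1})\big)$$
for $(k+1)$-spherical $V$ and $W_i$, and regard it as a functor of free $R$-modules. It takes sums in $V$ to products, so it is an additive functor of $V$ with values in abelian groups. By \eqref{eq:Lambda} and Lemma \ref{lem:conn}, it is reduced and of finite degree in each $W_i$. Since $p\ge2$, the bifunctor $A_j(Q,P)=A_j'(Q;P,\dots,P)$ is diagonal.

Taking $f=\id$ gives bijections $\pi_jK\cong A_j(R^n,R^n)$, which are group isomorphisms for $j\ge1$. By naturality they are equivariant for conjugation by $\pi_0\aut(Z)$, and hence by $\pi_0\aut(N_pZ)$. They also take stabilization to the structure map of $(A_j)_\infty$. Indeed, $a\vee\id$ is characterized by restricting to $a$ on the old summands and to the inclusion on the new one.

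It remains to check the group structure for $j=0$. Write $a,b\in\pi_0K$ as translates $\id+\alpha$ and $\id+\beta$, with $\alpha,\beta\in\pi_1\map(Z,\Lambda_pZ)$. The fibre sequence \eqref{eq:tower} is natural for all maps of diagrams that vanish on singletons. So $a\circ b=a+a_*\beta$, where $a_*$ is induced by the action of $a$ on $\Lambda_pZ$. In $\aut(N_pZ)$, the element $a$ is homotopic to $N_p\gamma$ for some $\gamma$ with $\Sigma\gamma\simeq\id$. Hence $a_*$ is the identity, and $a\circ b=\id+(\alpha+\beta)$.

The fibre of $Y_p\to Y_{p-1}$ is the colimit of the spaces $\B K$, so its $(j+1)$-st homotopy group is $(A_j)_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cogroup}]
Fix $q$, and put $Y^k=\hocolim_n\B\aut(\Sigma^kX_n)$. The fibre of $\B\GL(E_X)\to\B\GL(R)$ is simply connected. For $j\ge1$, its $(j+1)$-st homotopy group is the module of finite matrices over $\pi_jE_X$, which comes from a biadditive bifunctor. So $\B\GL(E_X)$ is $q$-good, by Proposition \ref{prop:good}.

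By Proposition \ref{prop:tower}(c), the map $Y^k\to\B\GL(E_X)$ is $(q+1)$-connected for large $k$. For such $k$, the space $Y^k$ is $q$-good and the map is a homology isomorphism in degrees $\le q$.

Now suppose that $Y^{k+1}$ is $q$-good. Factor the suspension map as
$$Y^k\to Y_p\to Y_{p-1}\to\dots\to Y_1=Y^{k+1},$$
with $p$ so large that the first map is $(q+1)$-connected. By Propositions \ref{prop:layers} and \ref{prop:good}, all these spaces are $q$-good, and all these maps are homology isomorphisms in degrees $\le q$. Downward induction on $k$ finishes the proof.
\end{proof}

\subsection{Applications}
Let $B$ be a connected pointed space. We regard $B\vee S^d_n$ as a retractive space over $B$, with the spheres mapping to the base point. Write $\aut^B_B(B\vee S^d_n)$ for its automorphisms as a retractive space. Waldhausen proved that taking $K$-theory classes induces, up to sign and translation, a homology isomorphism
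\begin{equation}\label{eq:Wald}
\hocolim_{k,n}\B\aut^B_B(B\vee S^k_n)\longrightarrow\A_0(B).
\end{equation}
Here the colimit over $k$ is taken along fibrewise suspension \cite[Theorems 2.1.5 and 2.2.1]{Wal85}. We can now omit this colimit.

\begin{cor}\label{cor:retractive}
For every $d\ge2$, the map $\hocolim_n\B\aut_B^B(B\vee S^d_n)\to\A_0(B)$ is a homology isomorphism.
\end{cor}

\begin{proof}
The object $X=B\vee S^d$ is a suspension in retractive spaces. The functor $\map(X,-)$ takes the fibre over the base point of $B$ and then applies $\Omega^d$. So $X$ is polynomial, by Corollary \ref{cor:wedge}.

This functor also preserves sifted colimits of retractive spaces with $(d-1)$-connected fibres. Therefore the colimit-preserving functor from $\C$ to retractive spaces is fully faithful on the objects $\Sigma^kX_n$. It follows that $\B\GL(E_X)$ is the source of \eqref{eq:Wald}, and Theorem \ref{thm:cogroup} applies.
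\end{proof}

\theoremone*

\begin{proof}
The space $X$ is a simply connected cogroup object. By Corollary \ref{cor:wedge}, $\cre_sF_X$ is $(s-\dim X)$-connected, so $X$ is polynomial. The first claim is then Theorem \ref{thm:cogroup}. For $X=S^d$, the proof of Corollary \ref{cor:retractive} with $B=*$ gives $F_X(L)=\Omega^d\Sigma^dL$ for all $L$. Hence $E_X$ is the sphere spectrum, and that corollary gives the last claim.
\end{proof}

\theoremthree*

\begin{proof}
The group $X=\Z$ is a cogroup object in nilpotent groups of class $\le c$, and $X_n=N_{c,n}$. The $\Gamma$-group $F_X$ is discrete. Its lower central quotients have degree $\le c$, so $X$ is polynomial and Theorem \ref{thm:cogroup} applies.

Let $G$ be the free simplicial group on $S^k$, which models $\Omega S^{k+1}$. Then $F_X(S^k)=G/\gamma_{c+1}G$. Put $\ell=\lceil\log_2(c+1)\rceil$. By Curtis' connectivity theorem \cite{Cur65}, $\gamma_{c+1}G$ is $(k-1+\ell)$-connected. So the unit $\mathbb S\to E_c$ is $\ell$-connected, and $\B\GL(\mathbb S)\to\B\GL(E_c)$ is $(\ell+1)$-connected. By \eqref{eq:Wald}, the source has the homology of $\A_0(*)$.
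\end{proof}

\section{Homotopy automorphisms of finite complexes}\label{sec:complexes}

Fix $d\ge2$ and a connected pointed space $B$, and put $R=\Z[\pi_1B]$. In this section $Y$ and $Y'$ denote connected pointed spaces over $B$. Maps between them are pointed and over $B$. The spheres $S^k$ and their wedge sums $S^k_m$ carry the constant map to $B$.

\subsection{Moduli spaces of complexes over a space}
We say that $Y\to X$ is \emph{finite of dimension $\le d$} if $X$ is equivalent under $Y$ to a space obtained by attaching finitely many cells of dimension $\le d$.

\begin{dfn}
Let $\M(Y)$ be the $\infty$-groupoid of factorizations $Y\to X\to B$ in which the first map is finite of dimension $\le d$ and the second is $d$-connected. Let $\sigma$ be its endomorphism $X\mapsto X\vee S^d$. Let
$$\chi\colon\M(Y)\to\A(B)$$
send $X$ to the class of the finite retractive space $X\cup_YB$.
\end{dfn}

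On $\A(B)$ we let $\sigma$ act by adding the class of $B\vee S^d$, so that $\chi$ commutes with $\sigma$. A map commuting with $\sigma$ is a \emph{stable equivalence} if it induces an isomorphism on $H_*(-)[\sigma^{-1}]$. This localization is the homology of the mapping telescope, so stable equivalences are closed under colimits.

\begin{thm}\label{thm:moduli}
If $\M(Y)$ is nonempty, then $\chi\colon\M(Y)\to\A(B)$ is a stable equivalence.
\end{thm}

We will compare the spaces $\M(Y)$ for varying $Y$ by two operations, both of which commute with $\sigma$. Let $f\colon Y\to Y'$ be a map.
\begin{itemize}
\item If $f$ is finite of dimension $\le d$, restriction defines $f^*\colon\M(Y')\to\M(Y)$.
\item If $f$ is $(d-1)$-connected, $X\mapsto X\cup_YY'$ defines $f_!\colon\M(Y)\to\M(Y')$.
\end{itemize}
For the inclusion $i\colon Y\to Y\vee S^d_m$, we have
\begin{equation}\label{eq:sigma}
i^*i_!\simeq\sigma^m.
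\end{equation}

Suppose that $Y'$ is obtained from $Y$ by attaching $m$ cells of dimension $k\ge1$. Then $Y'$ is the pushout $Y\cup_\phi*$ of a map $\phi\colon S^{k-1}_m\to Y$ of pointed spaces over $B$. In $Y'$, this map factors through $*$. Hence, under either copy of $Y'$, there is an equivalence
\begin{equation}\label{eq:double}
Y'\cup_YY'\simeq Y'\vee S^k_m.
\end{equation}

\subsection{Cells of dimension less than $d$}

\begin{prop}\label{prop:low}
If $f\colon Y\to Y'$ attaches finitely many cells of dimensions between $1$ and $d-1$, then $f^*$ is a stable equivalence.
\end{prop}

\begin{proof}
Let $X\in\M(Y)$. Any map $Y'\to X$ under $Y$ and over $B$ makes $X$ an object of $\M(Y')$. Indeed, it factors as $Y'\to X\cup_YY'\to X$, and the second map is equivalent to attaching one $(k+1)$-cell for each $k$-cell of $(Y',Y)$. So the fibre of $f^*$ over $X$ is the space of all such maps. This space is nonempty and connected, because the fibre $F_X$ of $X\to B$ is $(d-1)$-connected. It suffices to treat a single cell, which we do in three steps.

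\emph{Step 1: $Y'=Y\vee S^{d-1}$.} The map $f^*$ has a section $z$, which equips $X$ with the constant map $S^{d-1}\to X$. It suffices to show that $z$ is surjective on homology after inverting $\sigma$.

Fix $q$ and $s>q$. An object of $\M(Y\vee S^{d-1}_{s+1})$ is an $X\in\M(Y)$ with maps $\zeta_0,\dots,\zeta_s\colon S^{d-1}\to X$ over $B$. For $1\le i\le s$, let $\rho_i$ replace $\zeta_i$ by the constant map, and put $\rho_I=\prod_{i\in I}\rho_i$. These maps act fibrewise in the fibration that forgets $\zeta_1,\dots,\zeta_s$. Its fibre is the $s$-th power of the connected space $\Omega^{d-1}F_X$. By the K\"unneth theorem, the idempotent $\prod_i(1-\rho_i)$ vanishes on the homology of the fibre in degrees $<s$. By the Serre spectral sequence, it is nilpotent, hence zero, on $H_q\M(Y\vee S^{d-1}_{s+1})$.

Consider the maps
$$\M(Y')\xrightarrow{\ \delta\ }\M(Y\vee S^{d-1}_{s+1})\xrightarrow{\ c\ }\M(Y').$$
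Here $\delta$ sets every $\zeta_i$ equal to the given map $\zeta_0$, and $c$ attaches $d$-cells along $\zeta_1,\dots,\zeta_s$ and retains $\zeta_0$. We have shown that
$$\sum_{I\subseteq\{1,\dots,s\}}(-1)^{|I|}(c\rho_I\delta)_*=0\quad\text{on }H_q\M(Y').$$
For $I=\{1,\dots,s\}$, the map $c\rho_I\delta$ is $\sigma^s$. If some $i$ is not in $I$, the cell attached along $\zeta_i=\zeta_0$ gives a natural nullhomotopy of $\zeta_0$ over $B$. In that case $c\rho_I\delta$ factors through $z$. Hence $\sigma^sH_q\M(Y')$ lies in the image of $z_*$.

\emph{Step 2: $Y'=Y\vee S^k$ with $1\le k<d-1$.} We use downward induction on $k$. The section $z\colon\M(Y)\to\M(Y')$ is given on fibres over $\M(Y)$ by $*\to\Omega^kF_X$. It is surjective on $\pi_0$, so $\M(Y')$ is the realization of its \v Cech nerve. The $p$-th term of this nerve has fibres $(\Omega^{k+1}F_X)^p$ over $\M(Y)$, and is $\M(Y\vee S^{k+1}_p)$. By induction, each term maps to $\M(Y)$ by a stable equivalence. Hence so does the realization.

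\emph{Step 3: an arbitrary $k$-cell.} The map $f^*$ is surjective on $\pi_0$, so $\M(Y)$ is the realization of its \v Cech nerve. By \eqref{eq:double}, the $p$-th term of this nerve is
$$\M(Y'\cup_Y\dots\cup_YY')\simeq\M(Y'\vee S^k_p).$$
By the first two steps, its projection to the first factor $\M(Y')$ is a stable equivalence. So the diagonal map from the constant simplicial space $\M(Y')$ is a levelwise stable equivalence. Its realization is $f^*$.
\end{proof}

\subsection{Cells of dimension greater than $d$}
In this subsection we assume that $Y\to B$ is $d$-connected. Any map between two such spaces is $(d-1)$-connected, so $\M$ is a functor of $Y$ under pushforward. Let $G_g(Y)$ be the automorphism group of $Y\vee S^d_g$ in $\M(Y)$.

\begin{lemma}\label{lem:Gg}
\leavevmode
\begin{itemize}
\item[(a)] The inclusion $\bigsqcup_g\B G_g(Y)\to\M(Y)$ is a stable equivalence.
\item[(b)] The functor $Y\mapsto\B G_g(Y)$ preserves sifted colimits.
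\item[(c)] The functor $L\mapsto H_q\B G_g(Y\vee(S^d\wedge L))$ on finite pointed sets has degree $\le q$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $X\in\M(Y)$. The map $Y\to X$ is an isomorphism on $\pi_i$ for $i\le d-1$. The cellular chain complex of the pair of universal covers is finite and free, and is exact below its top degree $d$. So $\pi_d(X,Y)\cong H_d(\widetilde X,\widetilde Y)$ is a stably free $R$-module. After applying $\sigma$ several times, it is free of some rank $g$.

The maps $\pi_dX\to\pi_d(X,Y)$ and $\pi_dY\to\pi_dB$ are surjective. So a basis can be represented by spheres in $X$ that are nullhomotopic in $B$. They define an equivalence $Y\vee S^d_g\to X$ in $\M(Y)$. Different values of $g$ give different components, and (a) follows.

(b) Let $F$ be the fibre of $Y\vee S^d_g\to B$. It is $(d-1)$-connected, and its formation preserves sifted colimits in $Y$. The space of endomorphisms of $Y\vee S^d_g$ under $Y$ and over $B$ is $(\Omega^dF)^g$, which therefore also preserves sifted colimits. The action on relative homology maps this space naturally to the constant set of $g\times g$ matrices over $R$. The group $G_g(Y)$ is the preimage of $\GL_g(R)$. So $G_g$ preserves sifted colimits, and hence so does $\B G_g$.

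(c) By Corollary \ref{cor:wedge}, the $t$-th cross effect in $L$ of $\pi_iF$ vanishes for $i\le t(d-1)$. The group $\pi_j\B G_g$ is $(\pi_{d+j-1}F)^g$ for $j\ge2$, and is a subset of this for $j=1$. After translating by the identity endomorphism, we see that its $t$-th cross effect is trivial for $j\le(t-1)(d-1)$. This includes all $j<t$, so Lemma \ref{lem:homdeg} applies.
\end{proof}

\begin{lemma}\label{lem:sphere}
For the inclusion $i\colon Y\to Y\vee S^d$, the map $i_!$ is a stable equivalence.
\end{lemma}

\begin{proof}
It is split injective on homology, by \eqref{eq:sigma} after inverting $\sigma$. By Lemma \ref{lem:Gg}(a), it suffices to show that each $x\in H_q\B G_g(Y\vee S^d)$ lies in the image of $i_!$ after some stabilizations.

Take $s>q$, and let $W=S^d_{s+1}$, with summands $e_0,\dots,e_s$. Let $j,\nabla\colon Y\vee S^d\to Y\vee W$ be the identity on $Y$, and represent $e_0$ and $e_0+\dots+e_s$, respectively, on the sphere. For $I\subseteq\{1,\dots,s\}$, let $\rho_I$ collapse the spheres $e_l$ with $l\in I$. By Lemma \ref{lem:Gg}(c), applied to $Y\vee S^d$,
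$$\sum_{I\subseteq\{1,\dots,s\}}(-1)^{|I|}\,j^*(\rho_I\nabla)_!\,x=0.$$
For $I=\{1,\dots,s\}$ we have $\rho_I\nabla\simeq j$, so this term is $\pm\sigma^sx$, by \eqref{eq:sigma}.

Suppose instead that some $l\in\{1,\dots,s\}$ is not in $I$. The class represented by $\rho_I\nabla$ then has coefficient $1$ at $e_l$. So there is a self-equivalence of $W$, under the sphere $e_0$, that carries this class to $e_l$. Such an equivalence does not change the operation $j^*(\rho_I\nabla)_!$. This operation therefore forgets the given marked sphere, wedges on $s$ new spheres, and marks one of those. That is,
$$j^*(\rho_I\nabla)_!\simeq i_!\,\sigma^{s-1}\,i^*.$$
Hence $\sigma^sx$ lies in the image of $i_!$.
\end{proof}

\begin{prop}\label{prop:high}
If $f\colon Y\to Y'$ is a map between spaces that are $d$-connected over $B$, then $f_!$ is a stable equivalence.
\end{prop}

\begin{proof}
By Lemma \ref{lem:Gg}(a), we may replace $\M$ by $\bigsqcup_g\B G_g$. Let $k\ge d$, and suppose that $Y\to Y\vee S^k$ induces a stable equivalence for every $Y$ that is $d$-connected over $B$. For $k=d$, this is Lemma \ref{lem:sphere}.

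Any $(k+1)$-cell attachment $Y\cup_\phi*$ is the realization of the bar construction $[p]\mapsto Y\vee S^k_p$. The inclusion of the constant simplicial object $Y$ induces a levelwise stable equivalence. By Lemma \ref{lem:Gg}(b), so does $Y\to Y\cup_\phi*$. This applies in particular to $Y\to Y\vee S^{k+1}$.

By induction, attaching any cell of dimension $>d$ induces a stable equivalence. The space $B$ is obtained from $Y$ by attaching such cells, so it is a filtered colimit of finite attachments. By Lemma \ref{lem:Gg}(b) again, $Y\to B$ induces a stable equivalence. The same holds for $Y'\to B$, and hence for $f$.
\end{proof}

\subsection{Cells of dimension $d$}

\begin{prop}\label{prop:middle}
Suppose that $f\colon Y\to Y'$ attaches finitely many $d$-cells, and that $Y'\to B$ is $d$-connected. Then $f^*$ is a stable equivalence.
\end{prop}

\begin{proof}
Write $Y'=Y\cup_\phi*$, with $\phi\colon S^{d-1}_m\to Y$. We show that both $f^*f_!$ and $f_!f^*$ are stable equivalences.

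The restriction $\M(Y\vee S^{d-1}_m)\to\M(Y)$ is a stable equivalence, by Proposition \ref{prop:low}. It has sections $z$ and $z_\phi$, which equip $X$ with the constant map and with $\phi$, respectively. Both are therefore stable equivalences. Let $c$ be the pushforward along the collapse $Y\vee S^{d-1}_m\to Y$. Since $cz\simeq\sigma^m$, the map $c$ is a stable equivalence. Hence so is $cz_\phi\simeq f^*f_!$.

Next let $i_1,i_2\colon Y'\to Y'\cup_YY'$ be the two inclusions. For $X\in\M(Y')$ we have $X\cup_YY'=X\cup_{Y'}(Y'\cup_YY')$, so $f_!f^*\simeq i_2^*(i_1)_!$. By \eqref{eq:double}, each of $i_1$ and $i_2$ is equivalent to the inclusion $Y'\to Y'\vee S^d_m$. So $(i_1)_!$ and $(i_2)_!$ are stable equivalences, by Proposition \ref{prop:high}. By \eqref{eq:sigma}, so is $i_2^*$. Hence $f_!f^*$ is a stable equivalence.
\end{proof}

\subsection{The stable homology}

\begin{proof}[Proof of Theorem \ref{thm:moduli}]
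Choose $X\in\M(Y)$, and write $f\colon Y\to X$ and $h\colon X\to B$ for its structure maps. Since $X$ and $Y$ are connected, we may build $X$ from $Y$ without $0$-cells. Consider the maps
$$\M(Y)\xleftarrow{\ f^*\ }\M(X)\xrightarrow{\ h_!\ }\M(B)\xrightarrow{\ \chi\ }\A(B).$$
Factoring $f$ through the relative $(d-1)$-skeleton, Propositions \ref{prop:low} and \ref{prop:middle} show that $f^*$ is a stable equivalence. The map $h_!$ is one by Proposition \ref{prop:high}. The last map is one by Lemma \ref{lem:Gg}(a) and Corollary \ref{cor:retractive}.

For $X'\in\M(X)$, there is a natural cofibre sequence of finite retractive spaces
$$X\cup_YB\longrightarrow X'\cup_YB\longrightarrow X'\cup_XB.$$
By Waldhausen's additivity theorem, $\chi f^*$ and $\chi h_!$ differ by translation by the fixed class $\chi(X)$. The theorem follows.
\end{proof}

\theoremtwo*

\begin{proof}
Let $\mathcal N$ be the $\infty$-groupoid of spaces $X'$ under $Y$ that are finite of dimension $\le d$ and whose $(d-1)$-st Postnikov section is equivalent to $B$ under $Y$. Taking this Postnikov section defines a map $\mathcal N\to\B\aut_Y(B)$. Since $B$ has no homotopy groups in degrees $\ge d$, a $d$-connected map $X'\to B$ is the same as an identification of the Postnikov section of $X'$ with $B$. So the fibre of this map is $\M(Y)$, which contains $X$.

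The map $\chi$ and its compatibility with $\sigma$ are natural for automorphisms of $B$ under $Y$. They therefore define a map
$$\mathcal N=\M(Y)\hq\aut_Y(B)\longrightarrow\A(B)\hq\aut_Y(B)$$
over $\B\aut_Y(B)$, commuting with $\sigma$. By Theorem \ref{thm:moduli} and the Serre spectral sequence, it induces a homology isomorphism on mapping telescopes.

The component of $X$ in the telescope of $\mathcal N$ is $\hocolim_g\B\aut_Y(X\vee S^d_g)$. On the target, $\sigma$ is an equivalence. The group $\pi_0\A(B)=\Z$ is generated by the class of $B\vee S^d$, which is a fixed point for $\aut_Y(B)$. Translation by its multiples identifies every component of the target with $\A_0(B)\hq\aut_Y(B)$. Restricting to the component of $X$ proves the theorem.
\end{proof}

\begin{thebibliography}{DWW03}

\bibitem[BF78]{BF78} A. K. Bousfield and E. M. Friedlander, \emph{Homotopy theory of $\Gamma$-spaces, spectra, and bisimplicial sets}, Lecture Notes in Math. 658, Springer, 1978, 80--130.

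\bibitem[BM20]{BM20} A. Berglund and I. Madsen, \emph{Rational homotopy theory of automorphisms of manifolds}, Acta Math. 224 (2020), 67--185.

\bibitem[Cur65]{Cur65} E. B. Curtis, \emph{Some relations between homotopy and homology}, Ann. of Math. 82 (1965), 386--413.

\bibitem[Dja12]{Dja12} A. Djament, \emph{Sur l'homologie des groupes unitaires \`a coefficients polynomiaux}, J. K-Theory 10 (2012), 87--139.

\bibitem[DWW03]{DWW03} W. Dwyer, M. Weiss and B. Williams, \emph{A parametrized index theorem for the algebraic $K$-theory Euler class}, Acta Math. 190 (2003), 1--104.

\bibitem[FP03]{FP03} V. Franjou and T. Pirashvili, \emph{Stable $K$-theory is bifunctor homology (after A. Scorichenko)}, Panor. Synth\`eses 16, Soc. Math. France, 2003, 107--126.

\bibitem[Gal11]{Gal11} S. Galatius, \emph{Stable homology of automorphism groups of free groups}, Ann. of Math. 173 (2011), 705--768.

\bibitem[Goo92]{Goo92} T. G. Goodwillie, \emph{Calculus II: Analytic functors}, K-Theory 5 (1992), 295--332.

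\bibitem[Goo03]{Goo03} T. G. Goodwillie, \emph{Calculus III: Taylor series}, Geom. Topol. 7 (2003), 645--711.

\bibitem[GRW17]{GRW17} S. Galatius and O. Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. II}, Ann. of Math. 186 (2017), 127--204.

\bibitem[Hop84]{Hop84} M. J. Hopkins, \emph{Formulations of cocategory and the iterated suspension}, Ast\'erisque 113--114 (1984), 212--226.

\bibitem[HV98]{HV98} A. Hatcher and K. Vogtmann, \emph{Cerf theory for graphs}, J. London Math. Soc. 58 (1998), 633--655.

\bibitem[LF25]{LF25} J. Lobo Fernandes, \emph{Stable moduli spaces of odd-dimensional manifold triads}, arXiv:2510.17986.

\bibitem[LS21]{LS} E. Lindell and B. Saleh, \emph{Representation stability for homotopy automorphisms}, arXiv:2105.11325.

\bibitem[Lur09]{Lur09} J. Lurie, \emph{Higher Topos Theory}, Ann. of Math. Stud. 170, Princeton Univ. Press, 2009.

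\bibitem[Lur17]{Lur17} J. Lurie, \emph{Higher Algebra}, 2017.

\bibitem[MPP19]{MPP} J. Miller, P. Patzt and D. Petersen, \emph{Representation stability, secondary stability, and polynomial functors}, arXiv:1910.05574.

\bibitem[Sch01]{Sch01} S. Schwede, \emph{Stable homotopy of algebraic theories}, Topology 40 (2001), 1--41.

\bibitem[Sto24]{Sto24} R. Stoll, \emph{The stable cohomology of self-equivalences of connected sums of products of spheres}, Forum Math. Sigma 12 (2024).

\bibitem[Szy14]{Szy14} M. Szymik, \emph{Twisted homological stability for extensions and automorphism groups of free nilpotent groups}, J. K-Theory 14 (2014), 185--201.

\bibitem[Szy19]{Szy19} M. Szymik, \emph{The rational stable homology of mapping class groups of universal nil-manifolds}, Ann. Inst. Fourier 69 (2019), 783--803.

\bibitem[Wal85]{Wal85} F. Waldhausen, \emph{Algebraic $K$-theory of spaces}, Lecture Notes in Math. 1126, Springer, 1985, 318--419.

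\bibitem[Whi39]{Whi39} J. H. C. Whitehead, \emph{Simplicial spaces, nuclei and $m$-groups}, Proc. London Math. Soc. 45 (1939), 243--327.

\bibitem[WJR13]{WJR13} F. Waldhausen, B. Jahren and J. Rognes, \emph{Spaces of PL Manifolds and Categories of Simple Maps}, Ann. of Math. Stud. 186, Princeton Univ. Press, 2013.

\end{thebibliography}

\end{document}
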